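\documentclass[11pt]{amsart}

\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\vol}{vol}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathcal L}
\newcommand{\TT}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title[Singular Isoperimetric Regions in Convex Bodies]{Singular Isoperimetric Regions in Smooth Convex Bodies and Positively Curved Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every sufficiently large dimension, we construct a smooth uniformly convex
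body whose unique least-area bisection has an interior singularity. The
bisecting hypersurface is a Simons cone, or the product of one with a line.
This disproves the conjecture of Sternberg and Zumbrun that volume-constrained
local minimizers of perimeter in convex domains are smooth in all dimensions,
even for global minimizers. The same construction gives metrics of positive
sectional curvature on spheres whose isoperimetric regions of half volume are
singular.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and main result}

Let $M$ be a compact Riemannian $n$-manifold, possibly with boundary. We write
$P(E)$ for the perimeter of a set $E\subset M$ in the interior of $M$, and we
identify sets that differ by a null set. An \emph{isoperimetric region} is a set
of least perimeter among all sets of the same volume. In the interior of $M$,
its boundary is smooth outside a closed set of Hausdorff dimension at most
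$n-8$; see Gonzalez--Massari--Tamanini \cite{GMT} and Morgan \cite{Morgan}.

For the Plateau problem, singularities do occur. Bombieri, De Giorgi and Giusti
\cite{BDG} showed that the Simons cone
\[
\{(x,y)\in\R^{m+1}\times\R^{m+1}:|x|=|y|\}
\]
minimizes area when $m\ge3$. Singular examples for the isoperimetric problem
came much later. Sternberg and Zumbrun \cite{SZ18} realized the Simons cone as a
volume-constrained local minimizer in a non-convex domain. Niu \cite{Niu}
constructed a closed eight-dimensional manifold with a singular isoperimetric
region.

Convexity is known to restrict minimizers. Sternberg and Zumbrun \cite{SZ99}
proved that the boundary of a local minimizer in a strictly convex domain is
connected. In a ball of any dimension, that boundary is a spherical cap or a
flat disk, by the work of Wang and Xia \cite{WX}. Sternberg and Zumbrun
conjectured that convexity rules out singularities altogether; see
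\cite{SZ99,SZ18} and the discussion by Jerison \cite{Jerison}. That is, they
expected a positive answer to the following question.

\begin{question}\label{question}
Let $\Omega\subset\R^n$ be a bounded smooth convex domain, and let $E$ be a local
minimizer of perimeter in $\Omega$ under a volume constraint. Is
$\partial E\cap\Omega$ a smooth hypersurface, whatever the dimension $n$?
\end{question}

We show that the answer is negative, already for global minimizers in uniformly
convex domains. The analogous statement for closed manifolds of positive
sectional curvature fails as well.

\begin{theorem}\label{thm:main}
There is an integer $n_0$ such that the following holds for every $n\ge n_0$.
\begin{enumerate}
\item[(a)] Write $\R^n=\R^{m+1}\times\R^{m+1}\times\R^k$, with $k\in\{0,1\}$
and coordinates $(x,y,h)$. There is a convex body $B\subset\R^n$, with the origin
in its interior and with $C^\infty$ boundary of positive principal curvatures,
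whose only isoperimetric regions of half volume are
\[
B\cap\{|x|>|y|\}\qquad\text{and}\qquad B\cap\{|x|<|y|\}.
\]
\item[(b)] There is a smooth metric of positive sectional curvature on
$\mathbb S^n$ with exactly two isoperimetric regions of half volume. They are
complementary. Their common boundary is singular at two points if $n$ is even,
and along a circle if $n$ is odd.
\end{enumerate}
\end{theorem}

To our knowledge, no singular example was known in either setting. We do not
compute $n_0$, and Question~\ref{question} is not decided here in the individual
dimensions $8\le n<n_0$.

\subsection{Strategy for the construction}

Our construction resembles, and takes its pancake from, the scheme by which Zhang \cite{Zhang} obtained positively curved
two-spheres whose first eigenfunction has many local maxima. That scheme starts
from a degenerate convex object on which the desired behavior is visible. It
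replaces the object by a sublevel set $\{\phi\le1\}$ of a strictly convex
function, and thickens this set to a convex \emph{pancake} whose boundary
smooths its metric double. The behavior is shown to persist near the degenerate
limit. Since positive curvature is an open condition, a last small change of
metric is then allowed.

Our degenerate object is an infinite elliptic cylinder which contains the vertex
of the Simons cone and whose boundary meets the cone at a right angle. Far along
the cylinder, the cone is almost a hyperplane. We perturb the cylinder to a
uniformly convex set $\{\phi\le1\}$ that still meets the cone orthogonally and is
thickest at a large distance $L$ along the axis. We then form the pancake
\[
B=\{(x,y,h):\phi(x,y)+|h|^2\le1\}.
\]
The solid pancake gives part (a). Its boundary gives part (b), after a conformal
change of size $O(1/m)$.

In \cite{Zhang} the thickness of the pancake tends to zero. Here the profile
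$\phi$ is fixed and the dimension tends to infinity. All but an exponentially
small part of the volume then lies in a region that we call the core, far from
the singular set. When $L$ is large, the isoperimetric problem in the core
collapses to a problem on a line with a nearly Gaussian weight, and the cone
corresponds to the midpoint of that line. The use of high dimension to generate
a log-concave weight is taken from de Dios Pont's counterexample to the hot
spots conjecture \cite{dDP}.

A strict local maximum survives a small perturbation, but a singular point need
not. The persistence step must therefore identify the minimizer exactly. We do
this with a sub-calibration in the sense of De Philippis and Paolini \cite{DP}.
It is built from the normal field of the cone and a drift field that points
toward the core. The drift field plays the role of a Lyapunov function, as in
\cite{BBCG}. The sub-calibration has the wrong sign only in the core. There we
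use the volume constraint and a slicing argument of the kind familiar from
isoperimetry in products \cite{Ros}.

\subsection{Paper Organization}

Section~\ref{sec:line} proves a rigidity lemma on the line.
Section~\ref{sec:profile} constructs $\phi$, and Section~\ref{sec:pancakes}
constructs the pancakes and their metrics. Section~\ref{sec:persistence}
contains the estimates in the core and the sub-calibration inequality. These
are combined in Section~\ref{sec:proof}. Standard facts on sets of finite
perimeter can be found in \cite{Maggi}.

\section{The one-dimensional tool}\label{sec:line}

For $0<T\le\pi\sqrt m/8$ and $\tau\in(-T,T)$, put
\[
\rho(\tau)=\cos^m\!\Big(\frac{2\tau}{\sqrt m}\Big),\qquad
\beta(\tau)=\max\Big\{-\frac\pi2,\min\Big\{\tau,\frac\pi2\Big\}\Big\},\qquad
u_0=\one_{\{\tau<0\}}.
\]
The weight $\rho$ is even, and $-\rho'/\rho\ge4\tau$ for $\tau\ge0$. Hence
\begin{equation}\label{eq:rho}
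\rho(\tau)\le e^{-2\tau^2},\qquad
\int_a^T\rho\le\frac{\rho(a)}{4a}\quad(0<a<T).
\end{equation}

\begin{lemma}[Rigidity of the half-line]\label{lem:line}
There is an absolute constant $\eps_0>0$ with the following property. Let
$m,T\ge1/\eps_0$, let $u:(-T,T)\to[0,1]$ have bounded variation, and let
$\lambda$ be measurable with $|\lambda-1|\le\eps_0$. Set
\begin{equation}\label{eq:W}
\vartheta=\min\{u,1-u\},\qquad W=\int|u-u_0|\,|\sin\beta|\,\rho\,d\tau .
\end{equation}
Suppose that
\begin{gather}
\int\rho\,|du|\le1+\eps_0,\qquad \int|u-u_0|\rho\le\frac12\int\rho,
\label{eq:H1}\\
\int\rho\,(du)_+\le40W,\label{eq:H2}\\
\int\vartheta|\sin\beta|\rho+\Big(\int\vartheta\rho\Big)^2
+\Big(\int(u-u_0)\lambda\rho\Big)^2\le\eps_0W.\label{eq:H3}
\end{gather}
Then $W=0$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of examples with $W>0$ in which $\eps_0$ is
replaced by $\eps\to0$. We omit the index of the sequence. By \eqref{eq:rho},
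$W\le2$. Also $\rho$ converges to $\rho_\infty=e^{-2\tau^2}$ locally uniformly,
and is dominated by it.

We first show that $W\to0$. By \eqref{eq:H1}, along a subsequence $u$ converges
in $L^1_{\rm loc}$. By \eqref{eq:H3}, the limit is the indicator of a set
carrying half of the mass of $\rho_\infty$. By lower semicontinuity, the sum of
$\rho_\infty$ over the boundary points of this set is at most $1$.

Suppose that $0$ is not a boundary point, and let $(a_1,a_2)\ni0$ be the largest
interval containing none. Its complement carries at least half of the mass. The
ratio $\rho_\infty(a)/\int_a^\infty\rho_\infty$ is strictly increasing in $a$, so
\[
\rho_\infty(a_1)+\rho_\infty(a_2)>
\frac{\int_{\R\setminus(a_1,a_2)}\rho_\infty}{\int_0^\infty\rho_\infty}\ge1,
\]
which is impossible. Thus $0$ is a boundary point, and it is the only one. The
second inequality in \eqref{eq:H1} shows that the limit is $u_0$. Hence $W\to0$.

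By the coarea formula and \eqref{eq:H2}, there is a level $\gamma\in(1/4,3/4)$
such that $F=\{u>\gamma\}$ is a finite union of intervals and the sum of $\rho$
over their left endpoints in $(-T,T)$ is at most $80W$. We have
\[
|u-\one_F|\le3\vartheta,
\]
so $\one_F\to u_0$ in $L^1_{\rm loc}$. Since $W\to0$, eventually no left
endpoint lies in $[-40,40]$. On this interval $F$ therefore agrees with
$\{\tau<\tau_*\}$, where $\tau_*\to0$.

Every point of $F$ above $40$ lies to the right of a left endpoint above $40$.
Every point of the complement of $F$ below $-40$ lies to the left of a left
endpoint below $-40$. Thus \eqref{eq:rho} gives
\[
\int\big|\one_F-\one_{\{\tau<\tau_*\}}\big|\,\rho\le\frac{80W}{160}=\frac W2 .
\]
Together with \eqref{eq:H3} and $\lambda\le2$, this yields
\[
\frac{|\tau_*|}2\le\Big|\int(\one_{\{\tau<\tau_*\}}-u_0)\lambda\rho\Big|
\le7\sqrt{\eps W}+W .
\]
Hence $\tau_*^2=o(W)$. Finally,
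\[
W\le3\int\vartheta|\sin\beta|\rho+\frac W2+\frac{\tau_*^2}2
\le\Big(\frac12+o(1)\Big)W,
\]
which contradicts $W>0$.
\end{proof}

\section{A convex function adapted to the Simons cone}\label{sec:profile}

\subsection{Coordinates}

Write $p=(x,y)\in\R^{m+1}\times\R^{m+1}$ as $x=(s+z,x')$ and $y=(s-z,y')$, with
$x',y'\in\R^m$. Set
\[
\xi=|x'|,\qquad\eta=|y'|,\qquad r=|p|,\qquad
q=|x|^2-|y|^2=4sz+\xi^2-\eta^2 .
\]
The \emph{reduced space} is the space $\R^4$ obtained for $m=1$, with signed
coordinates $(s,z,\xi,\eta)$. A smooth function $F$ on it that is even in $\xi$
and in $\eta$ is a smooth function of $(s,z,\xi^2,\eta^2)$ \cite{Whitney}. It
therefore \emph{lifts} to a smooth function on $\R^{2m+2}$ for every $m$. The
Hessian of the lift consists of the reduced Hessian and the eigenvalues
$F_\xi/\xi$ and $F_\eta/\eta$, which are averages of $F_{\xi\xi}$ and
$F_{\eta\eta}$. On a centered ball, upper and lower Hessian bounds thus pass to
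the lift, uniformly in $m$.

For $r>0$, define $t\in[-\pi/4,\pi/4]$ by
\[
|x|=r\cos(\pi/4+t),\qquad |y|=r\sin(\pi/4+t).
\]
Then $q=-r^2\sin2t$. For $|t|<\pi/4$, project $p$ to the cone $\{q=0\}$ by
\[
\hat x=\frac r{\sqrt2}\frac x{|x|},\qquad\hat y=\frac r{\sqrt2}\frac y{|y|},
\]
and put $\hat\xi=|\hat x'|$ and $\hat\eta=|\hat y'|$. In the coordinates
$(\hat x,\hat y,t)$, the Euclidean volume element depends on $t$ through the
factor $\cos^m2t$. Hence the unit field $\bar\nu=r\nabla t=r^{-1}\partial_t$
satisfies
\begin{equation}\label{eq:div-bar}
\dv\bar\nu=-\frac{2m}r\tan2t .
\end{equation}
On the cone we have $\bar\nu=-D/r$, where
\[
D=\tfrac12\nabla q=z\partial_s+s\partial_z+\xi\partial_\xi-\eta\partial_\eta .
\]
Direct computation gives
\begin{equation}\label{eq:D}
Dq=2r^2,\qquad D(r^2)=D(\xi^2+\eta^2+4z^2)=2q,\qquad D(\xi\eta)=D(s^2-z^2)=0 .
\end{equation}

Let $\sigma(x,y)=(y,x)$. We call a smooth reduced function $F$ \emph{admissible}
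if it is even in $\xi$ and $\eta$, is invariant under $\sigma$, and satisfies
$DF=0$ on $\{q=0\}$. The last condition says that its level sets meet the cone
orthogonally. A smooth function of admissible functions is admissible.

\subsection{Perturbation of the cylinder}

Fix $L\ge1$. Let $p_0$ be the reduced point
$(s,z,\xi,\eta)=(L,0,2^{-1/2},2^{-1/2})$, and put $r_0=|p_0|=\sqrt{2L^2+1}$.
Near $p_0$, the functions $(r,\hat\xi,\hat\eta,t)$ are reduced coordinates.

\begin{proposition}\label{prop:phi}
There is an admissible function $\phi$ on $\{r\le r_0+2\}$ with positive definite
Hessian such that $\phi(0)<1$, $\phi>1$ on $\{r=r_0+2\}$, and
\begin{align}
\phi&=\phi(0)+r^2&&\text{near }0,\label{eq:phi-0}\\
\phi&=\psi:=(r-r_0)^2+\hat\xi^2+\hat\eta^2+(\hat\xi-\hat\eta)^2
&&\text{near }p_0.\label{eq:phi-core}
\end{align}
\end{proposition}

\begin{proof}
\emph{Step 1: a global function.}
Let $\alpha$ be a smooth function of $\xi^2\eta^2$ that vanishes when
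$\xi^2\eta^2\le1/16$ and equals $1$ when $\xi^2\eta^2\ge1/8$. For a constant $K$,
define
\[
\chi=s^2-z^2+L^2-2Ls\alpha+\frac{Lzq\alpha}{r^2}+Kq^2 .
\]
This function is smooth because $\alpha$ vanishes near the origin. By
\eqref{eq:D}, on the cone we have $D\chi=-2Lz\alpha+2Lz\alpha=0$, so $\chi$ is
admissible. Both $\chi$ and $d\chi$ vanish at $p_0$. On $\{r\le r_0+2\}$,
\[
\chi_{ss}\ge2-C|z|+32Kz^2,
\]
with $C$ independent of $K$. Fix $K$ so large that $\chi_{ss}\ge1$.

The function $\xi^2+\eta^2+4z^2$ defines our cylinder. It is admissible by
\eqref{eq:D}, and its Hessian is non-negative with kernel $\R\partial_s$. Hence
$\xi^2+\eta^2+4z^2+\eps\chi$ has positive definite Hessian on the ball for small
$\eps>0$. We also require $\eps L^2<1$.

Add a smooth convex non-decreasing function of $r^2$ that vanishes for
$r\le r_0+1$ and is sufficiently large at $r=r_0+2$. The result $\phi_1$ is
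admissible, has positive definite Hessian, and exceeds $1$ on $\{r=r_0+2\}$.
Moreover,
\[
\phi_1(0)<1,\qquad d\phi_1(0)=0,\qquad
\phi_1(p_0)=1,\qquad d\phi_1(p_0)=\sqrt2\,(d\xi+d\eta).
\]

\emph{Step 2: the local model.}
The function $\psi$ is $\sigma$-invariant and independent of $t$, so it is
admissible near $p_0$ and its mirror images. Put $\kappa=q/r^2$ and
$w=\xi-\eta$. Then $\hat\xi^2=\xi^2/(1+\kappa)$ and
$\hat\eta^2=\eta^2/(1-\kappa)$. Expanding at $p_0$ gives
\[
\psi=(r-r_0)^2+\tfrac12(\xi+\eta)^2+\tfrac12(w-\sqrt2\kappa)^2
+(w-\kappa/\sqrt2)^2+O(|p-p_0|^3).
\]
The differentials of $r$, $\xi+\eta$, $w$ and $\kappa$ are independent at $p_0$.
So $\psi$ has positive definite Hessian at $p_0$. It also has the same $1$-jet
there as $\phi_1$.

\emph{Step 3: gluing.}
The admissible function
\[
Q=(r-r_0)^2+(\hat\xi-2^{-1/2})^2+(\hat\eta-2^{-1/2})^2+t^2
\]
is comparable to $|p-p_0|^2$ near $p_0$. Let $\Theta:\R\to[0,1]$ be smooth,
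equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For small $\delta>0$,
put $\Theta_\delta=\Theta(\delta\log(1/Q))$. This cutoff equals $1$ near $p_0$,
its support shrinks to $p_0$ as $\delta\to0$, and
\[
|\nabla^j\Theta_\delta|\le C\delta|p-p_0|^{-j}\qquad(j=1,2).
\]
Since $\psi-\phi_1$ has zero $1$-jet at $p_0$, the admissible function
$\phi_1+\Theta_\delta(\psi-\phi_1)$ has Hessian
\[
(1-\Theta_\delta)\nabla^2\phi_1+\Theta_\delta\nabla^2\psi+O(\delta).
\]
This is positive definite for small $\delta$. Make the same change at the mirror
images of $p_0$. Then repeat the gluing at the origin, with $\phi_1(0)+r^2$ in
place of $\psi$ and $r^2$ in place of $Q$.
\end{proof}

\section{Smooth positively curved pancakes}\label{sec:pancakes}

Lift $\phi$ to $\R^{2m+2}$ and set
\[
B=\{(p,h)\in\R^{2m+2}\times\R^k:\ r\le r_0+2,\ \phi(p)+|h|^2\le1\}.
\]
This is a smooth convex body with the origin in its interior. The principal
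curvatures of $\partial B$ lie between two positive constants independent of $m$.
Let $N$ be its outward unit normal. We treat two cases together:
\[
\text{\emph{solid case:}}\ \ M=B,\ k\in\{0,1\};\qquad
\text{\emph{closed case:}}\ \ M=\partial B,\ k\in\{1,2\}.
\]
In the closed case, statements about $\partial M$ are void. Let $n=\dim M$, let
$g_0$ be the induced metric, and put
\[
\Sigma=M\cap\{q=0\},\qquad E_0=M\cap\{t<0\},\qquad P_0=(p_0,0).
\]

From now on, $c$ and $C$ are positive constants independent of $m$. They may
depend on $L$ unless they are called \emph{absolute}. A neighborhood of $P_0$
always means the lift of a fixed reduced neighborhood.

Reduced vector fields that commute with the sign changes of $\xi$ and $\eta$
also lift. For such a field $Y$, the function
\[
\LL Y=\frac{Y\xi}\xi+\frac{Y\eta}\eta=Y\log(\xi\eta)
\]
extends smoothly across $\{\xi\eta=0\}$. The volume element of $g_0$ is
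$(\xi\eta)^{m-1}$ times the product of the reduced volume element and that of
$\mathbb S^{m-1}\times\mathbb S^{m-1}$. Hence
\begin{equation}\label{eq:div-lift}
\dv_{g_0}Y=\dv_{\rm red}Y+(m-1)\LL Y .
\end{equation}

\begin{lemma}\label{lem:max}
In the reduced quadrant $\xi,\eta\ge0$, the maximum of $\xi\eta$ on $B$ is $1/2$
and is attained only at $P_0$. At no other point of $\partial B$ with
$\xi,\eta>0$ is $\nabla\log(\xi\eta)$ parallel to $N$.
\end{lemma}

\begin{proof}
Suppose that $\nabla\log(\xi\eta)$ is a multiple of $N$ at a boundary point. The
multiple is positive, because $\phi_\xi>0$ for $\xi>0$. Since $\log(\xi\eta)$ is
concave and $B$ is strictly convex, that point is the unique maximizer. By
\eqref{eq:phi-core}, $P_0$ is such a point.
\end{proof}

In the closed case, $\Sigma$ need not be minimal for $g_0$. Its mean curvature
does not grow with $m$, however, so a small conformal change removes it.

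\begin{proposition}[The metric]\label{prop:metric}
There are $t_0>0$ and a $\sigma$-invariant lifted function $\omega$, both
independent of $m$, with $\omega=0$ on $\Sigma$ and $\omega\equiv0$ in the solid
case, such that $g=e^{2\omega/(n-1)}g_0$ has the following properties for
large $m$.
\begin{enumerate}
\item[(i)] In the closed case, $g$ has positive sectional curvature.
\item[(ii)] On $\{r>0,\ |t|\le t_0\}$, the function $\ell=|\nabla^gt|_g^{-1}$ and
the unit field $\nu=\ell\,\nabla^gt$ are smooth and satisfy
\[
\ell\ge cr,\qquad|\dv_g\nu|\le\frac{Cm|t|}r,\qquad
|\nu\cdot N|\le C|t|\ \text{ on }\partial M .
\]
\item[(iii)] Near $P_0$ we have $\ell=re^{\omega/(n-1)}$, the field
$\nu=\ell^{-1}\partial_t$ is tangent to $\partial M$, and
\begin{equation}\label{eq:div-core}
\dv_g\nu=-\frac{2m}\ell\tan2t .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
By admissibility, $\bar\nu\cdot N=0$ on $\partial B\cap\{t=0\}$. By
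\eqref{eq:phi-0} and \eqref{eq:phi-core}, the same identity holds on $\partial B$
near $\{r=0\}$ and near $P_0$. Compactness gives $|\bar\nu\cdot N|\le C|t|$ for
small $|t|$. Together with \eqref{eq:div-bar}, this proves the solid case, with
$\nu=\bar\nu$.

In the closed case, let $\nu_0$ be the normalized tangential part of $\bar\nu$.
It is defined for $|t|\le2t_0$ if $t_0$ is small. Put
$H=\langle\nabla_N\bar\nu,N\rangle$. This is a lifted function, independent of
$m$ and odd under $\sigma$. It vanishes near $\{r=0\}$, since there $N$ is
parallel to $(p,h)$ and $\bar\nu$ is homogeneous of degree zero. On $\Sigma$,
near $\{r=0\}$ and near $P_0$, we have $\nu_0=\bar\nu$. Taking the trace of
$\nabla\bar\nu$ over the level sets of $t$ in $M$ gives, at these points,
\begin{equation}\label{eq:div-nu0}
\dv_{g_0}\nu_0=-\frac{2m}r\tan2t-H .
\end{equation}

Solve $\nu_0\omega=H$ along the flow lines of $\nu_0$, with $\omega=0$ on
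$\Sigma$. Multiply the solution by an even cutoff in $t$ that equals $1$ for
$|t|\le t_0$ and is supported in $|t|<2t_0$. Near $\{r=0\}$ the flow preserves
$r$, so $\omega$ vanishes there. Hence $\omega$ is smooth on $M$, and it is
$\sigma$-invariant. For $|t|\le t_0$ we have $\nu=e^{-\omega/(n-1)}\nu_0$ and
\[
e^{\omega/(n-1)}\dv_g\nu=\dv_{g_0}\nu_0+H
=(\dv_{\rm red}\nu_0+H)+(m-1)\LL\nu_0 .
\]
With \eqref{eq:div-nu0}, this proves (iii), and also (ii) near $\{r=0\}$. It
further shows that the right-hand side vanishes on $\Sigma$ for every $m$. Thus
the reduced functions $\dv_{\rm red}\nu_0+H$ and $\LL\nu_0$ both vanish on
$\Sigma$. They are $O(|t|)$ away from $\{r=0\}$, which completes (ii).

The sectional curvatures of $g_0$ are at least $c$, and the gradient and Hessian
of $\omega/(n-1)$ have operator norm $O(1/m)$. The formula for curvature under a
conformal change gives (i).
\end{proof}

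In the solid case we also write $\nu_0=\bar\nu$. In both cases, since $\LL D=0$,
\begin{equation}\label{eq:nu0}
\LL\nu_0=0\ \text{ on }\Sigma\cap\{r>0\},\qquad
\nu_0\cdot N=0\ \text{ on }\Sigma\cap\partial M\cap\{r>0\}.
\end{equation}
From now on, volume, perimeter and divergence refer to $g$. Since $\sigma$ is an
isometry, $\vol(E_0)=\frac12\vol(M)$.

\section{Concentration and persistence of the cone}\label{sec:persistence}

\subsection{The core}

Near $P_0$, put $\hat w=\hat\xi-\hat\eta$ and $\theta=1-\phi-|h|^2$. Then
$\theta\ge0$ in the solid case and $\theta=0$ in the closed case. The functions
$(\theta,r,\hat w,h)$ are reduced coordinates on $\Sigma$, with $\theta$ omitted
in the closed case. By \eqref{eq:phi-core},
\begin{equation}\label{eq:weight}
2\hat\xi\hat\eta=1-\theta-(r-r_0)^2-2\hat w^2-|h|^2 .
\end{equation}
Let $S$ be the neighborhood of $P_0$ in $\Sigma$ given in these coordinates by
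\[
\theta<\delta,\qquad(r-r_0)^2+2\hat w^2+|h|^2<\delta .
\]
Let $dA$ be the area element of $\Sigma$, and let $A$ be the area of $S$. The
\emph{core} is
\[
U=\{(\hat x,\hat y,h)\in S,\ |t|<t_1\}\cong S\times(-t_1,t_1).
\]

We fix $\delta$ and $t_1<\min\{t_0,\pi/8\}$ small and independent of $m$. Then
Proposition~\ref{prop:metric}(iii) holds on $U$, and $g=\ell^2dt^2+g_t$ there.
For large $m$, we have $L\le\ell\le2L$ on $U$, and each slice metric $g_t$ is
$2$-bi-Lipschitz to the metric of $S$. By \eqref{eq:div-core}, the area element
of $g_t$ is $\cos^m2t\,dA$. With $\tau=\sqrt m\,t$ and $\rho$ as in
Section~\ref{sec:line}, we obtain
\begin{equation}\label{eq:volume}
d\!\vol=m^{-1/2}\ell\,\rho(\tau)\,dA\,d\tau\qquad\text{on }U .
\end{equation}

\begin{lemma}\label{lem:core}
There is an absolute constant $c_0>0$ such that, if $\delta$ is small enough and
$m$ is large, the relative perimeter of every $F\subset S$ satisfies
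\begin{equation}\label{eq:cheeger}
P(F;S)\ge c_0\sqrt m\,\min\Big\{\int_FdA,\int_{S\setminus F}dA\Big\}.
\end{equation}
Moreover, for large $m$ and all $\eps>0$,
\begin{equation}\label{eq:tail}
P(E_0)\le(1+e^{-cm})A,\qquad
\vol\big(\{|t|\le\eps\}\setminus U\big)\le\eps\,e^{-cm}A .
\end{equation}
\end{lemma}

\begin{proof}
The set $S$ is the product of a convex coordinate domain and
$\mathbb S^{m-1}\times\mathbb S^{m-1}$. The first components of $\hat x$ and
$\hat y$ are $(r^2/2-\hat\xi^2)^{1/2}$ and $(r^2/2-\hat\eta^2)^{1/2}$. Their
differentials at $P_0$ are bounded independently of $L\ge1$. So, for small
$\delta$, the metric of $S$ is at most an absolute multiple of the product of
the coordinate metric and the two unit round metrics.

Also for small $\delta$, the measure $dA/A$ agrees within a factor $2$ with the
product of the uniform probability measures on the spheres and a probability
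measure $\mu$ on the coordinate domain. The density of $\mu$ is proportional to
the $(m-1)$-st power of \eqref{eq:weight}, so $\mu$ is log-concave. Rescale
$\theta$ by $m$ and $(r-r_0,\hat w,h)$ by $\sqrt m$. Dominated convergence shows
that, for large $m$, the second moment of $\mu$ about $P_0$ is at most $C/m$,
with $C$ absolute.

We use the following theorem of Kannan--Lov\'asz--Simonovits \cite{KLS} and
Bobkov \cite{Bobkov}. If a log-concave probability measure $\mu$ has second
moment at most $\varsigma^2$ about some point, then
\[
\int\Big|G-\int G\,d\mu\Big|\,d\mu\le C\varsigma\int|\nabla G|\,d\mu
\]
for all Lipschitz $G$, with $C$ absolute. By the spherical isoperimetric
inequality, the same estimate holds on $\mathbb S^{m-1}$ with
$\varsigma=m^{-1/2}$. Averaging over one factor at a time, we obtain it on the
product with constant $Cm^{-1/2}$. Approximating $\one_F$ by smooth functions
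gives \eqref{eq:cheeger}.

By Lemma~\ref{lem:max}, there is $c>0$ such that $\xi\eta\le\frac12-2c$ outside
$U$. On the other hand, $\xi\eta\ge\frac12-c$ on a subset of $S$ of fixed
positive reduced area. The reduced area of $\Sigma$ is finite, and the reduced
volume of $\{|t|\le\eps\}$ is at most $C\eps$. The conformal factor changes
volumes by a bounded factor. Comparing the weights $(\xi\eta)^{m-1}$ proves
\eqref{eq:tail}.
\end{proof}

\subsection{A drift field}

\begin{lemma}\label{lem:drift}
There are $t_2>0$ and a smooth lifted vector field $Y$ on $M\cap\{r>0\}$, both
independent of $m$, with the following properties for large $m$. We have
$|Y|\le1/4$ everywhere and $Yt=0$ where $|t|\le t_2$. Moreover,
\begin{align*}
\dv Y&\ge-C\ \text{ in }U,& Y\cdot N&\le0\ \text{ on }\partial M\cap U,\\
\dv Y&\ge cm/r\ \text{ in }M\setminus U,&
Y\cdot N&\le-c\ \text{ on }\partial M\setminus U .
\end{align*}
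\end{lemma}

\begin{proof}
We work in the reduced space and keep all objects symmetric under the sign
changes of $\xi$ and $\eta$. Near each point $Z$ of the compact set
$M\setminus U$, we first find a bounded field $Y$ such that
\begin{equation}\label{eq:local-drift}
\LL Y\ge c/r,\qquad|\dv_{\rm red}Y|\le C/r,\qquad
Y\cdot N\le-c\ \text{ on }\partial M .
\end{equation}

Suppose that $r(Z)=0$. In the solid case take $Y=(p/r,-h)$. Then $\LL Y=2/r$. At
nearby boundary points $N$ is a positive multiple of $(p,h)$, and
$Y\cdot(p,h)=r-|h|^2\le-c$. In the closed case take the tangential part of
$(p/r,0)$, for which $\LL Y=2/r+O(r)$. In both cases $Yt=0$.

Suppose that $r(Z)>0$. By continuity, it suffices to arrange $\LL Y>0$ at $Z$,
and also $Y\cdot N<0$ at $Z$ if $Z\in\partial M$. If $\xi\eta\ne0$ at $Z$, such a
vector exists by Lemma~\ref{lem:max}. If $\xi=0$ at $Z$, take
$3\xi\partial_\xi-(p,h)$ in the solid case, and the tangential part of
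$\xi\partial_\xi$ in the closed case. Both satisfy $\LL Y=1$ at $Z$. The first
points inward at $Z$ because the origin is interior to $B$. The case $\eta=0$ is
symmetric.

If $r(Z)>0$ and $Z\in\Sigma$, replace $Y$ by $Y-g_0(Y,\nu_0)\nu_0$. By
\eqref{eq:nu0}, this changes neither $\LL Y$ nor $Y\cdot N$ at $Z$, and now
$Yt=0$ near $Z$. If $Z\notin\Sigma$, choose the neighborhood of $Z$ with closure
disjoint from $\Sigma$.

Add finitely many of these fields, multiplied by non-negative cutoffs whose sum
is positive on $M\setminus U$. Then multiply by a small constant. The result
satisfies \eqref{eq:local-drift} outside $U$. Everywhere it satisfies
$\LL Y\ge0$ and $|\dv_{\rm red}Y|\le C/r$, with $Y\cdot N\le0$ on $\partial M$.
Also $Yt=0$ for small $|t|$. By \eqref{eq:div-lift},
\[
\dv Y=\dv_{\rm red}Y+(m-1)\LL Y+\frac n{n-1}\,Y\omega,
\]
and the lemma follows.
\end{proof}

\subsection{A sub-calibration inequality}

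Regard $\beta=\beta(\sqrt m\,t)$ as a function on $M\cap\{r>0\}$, and define
\[
X=\cos\beta\;\nu+\sin\beta\;Y .
\]
The first term vanishes for $|t|\ge\pi/(2\sqrt m)$. So, for large $m$, the field
$X$ is well defined and locally Lipschitz on $\{r>0\}$, and $Y\perp\nu$ wherever
$\cos\beta\ne0$. In particular $|X|\le1$, and $X=\nu$ on $\Sigma$.

Let $E\subset M$ have finite perimeter, with outer unit normal $\nu_E$ and
reduced boundary $\partial^*E$ in the interior of $M$. Let $E_\tau\subset S$ be
the slice of $E\cap U$ at height $\tau$. Put
\begin{equation}\label{eq:u}
f=\one_E-\one_{E_0},\qquad u(\tau)=\frac1A\int_{E_\tau}dA,\qquad
\TT=\int_{\partial^*E}(1-X\cdot\nu_E)\ge0 .
\end{equation}
Define $\vartheta$ and $W$ from $u$ by \eqref{eq:W}, with $T=t_1\sqrt m$.

\begin{proposition}\label{prop:calibration}
For all large $m$, every $E$ with $P(E)\le P(E_0)$ satisfies
\begin{equation}\label{eq:calibration}
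\TT+cm\int_{M\setminus U}|f|\,|\sin\beta|\le8AW .
\end{equation}
\end{proposition}

\begin{proof}
Since $Y\beta=0$, we have almost everywhere
\[
\dv X=\co s\beta\,\dv\nu
-\frac{\sqrt m}\ell\sin\beta\;\one_{\{|\tau|<\pi/2\}}+\sin\beta\,\dv Y .
\]
We also have $|t|\cos\beta\le|\sin\beta|/\sqrt m$. Outside $U$,
Proposition~\ref{prop:metric}(ii) and Lemma~\ref{lem:drift} therefore give, for
large $m$,
\[
\sgn(t)\dv X\ge\frac{cm-C\sqrt m}r\,|\sin\beta|\ge c'm|\sin\beta|,
\]
and, on $\partial M\setminus U$,
\[
\sgn(t)\,X\cdot N\le\Big(\frac C{\sqrt m}-c\Big)|\sin\beta|\le0 .
\]

In $U$ we use \eqref{eq:div-core} and the bound $|\tan2t|\le3|t|$, valid on the
support of $\cos\beta$. They give
\[
\sgn(t)\dv X\ge-\Big(\frac{7\sqrt m}\ell+C\Big)|\sin\beta|
\ge-\frac{8\sqrt m}\ell|\sin\beta| .
\]
On $\partial M\cap U$ we have $\sgn(t)\,X\cdot N=|\sin\beta|\,Y\cdot N\le0$.

Apply the divergence theorem to $E$ and to $E_0$. The set $\{r=0\}$ can be removed
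by a cutoff in $r$, since it has codimension $2m+2$, the field $X$ is bounded,
and $\dv X=O(1/r)$ for fixed $m$. Subtracting the two identities gives
\[
P(E)-P(E_0)=\TT+\int_Mf\dv X-\int_{\partial M}f\,X\cdot N .
\]
Both $f$ and its boundary trace satisfy $ft\ge0$. By \eqref{eq:volume},
\[
\sqrt m\int_U\frac{|f|\,|\sin\beta|}\ell=AW .
\]
Inserting the pointwise bounds proves \eqref{eq:calibration}.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\eps_0$ and $c_0$ be the absolute constants of Lemmas~\ref{lem:line} and
\ref{lem:core}. Choose $L\ge1$ so large that $\Lambda=c_0L/2$ satisfies
\begin{equation}\label{eq:L}
\frac{40}\Lambda+\frac{240}{\Lambda^2}\le\frac{\eps_0}2 .
\end{equation}
For this $L$, fix $\phi$, $\omega$, $U$ and $Y$ as above. Finally take $m$ large.

Let $\vol(E)=\frac12\vol(M)$ and $P(E)\le P(E_0)$. We claim that $E$ is $E_0$ or
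its complement. Since $|(1-u)-u_0|=1-|u-u_0|$, we may assume, after passing to
the complement, that the second inequality in \eqref{eq:H1} holds. We verify the
remaining hypotheses of Lemma~\ref{lem:line}. By \eqref{eq:tail}, $P(E)\le2A$.

\emph{Step 1: the tilt of $\partial^*E$.}
On $\partial^*E\cap U$, put $a=\nu_E\cdot\nu$ and $b=\sqrt{1-a^2}$. Where
$|\tau|<\pi/2$ we have
\[
X\cdot\nu_E\le a\cos\beta+\tfrac14b|\sin\beta|,
\]
and elsewhere $X\cdot\nu_E\le1/4$. It follows that $1-X\cdot\nu_E$ is at least
each of $\frac34b|\sin\beta|$, $\frac34a_-$ and $\frac{15}{32}b^2$, where
$a_-=\max\{-a,0\}$. By \eqref{eq:calibration},
\begin{equation}\label{eq:tilt}
\int_{\partial^*E\cap U}\big(b|\sin\beta|+a_-+b^2\big)\le5\TT\le40AW .
\end{equation}

\emph{Step 2: variation across the slices.}
For a compactly supported test function $\gamma(t)$, the field $\gamma\nu/\rho$
has divergence $\gamma'/(\ell\rho)$ and is tangent to the lateral boundary of
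$U$. By the divergence theorem and \eqref{eq:volume}, the measure $A\rho\,du$ is
the push-forward under $\tau$ of $-a$ times area on $\partial^*E\cap U$. Hence
\[
\int\rho\,|du|\le\frac{P(E)}A\le1+e^{-cm},\qquad\int\rho\,(du)_+\le40W .
\]
This gives \eqref{eq:H1} and \eqref{eq:H2}.

\emph{Step 3: perimeter within the slices.}
The tangential gradient of $t$ along $\partial^*E$ has length $b/\ell$. For
almost every $\tau$, the perimeter of $E_\tau$ for the slice metric is at least
$\frac12\rho(\tau)P(E_\tau;S)$. The coarea formula, \eqref{eq:cheeger} and
$\ell\ge L$ therefore give, for every Borel function $\gamma(\tau)\ge0$,
\[
\int_{\partial^*E\cap U}\gamma\,b\ge\Lambda A\int\gamma\,\vartheta\rho\,d\tau .
\]
Take $\gamma=|\sin\beta|$ and then $\gamma=1$. By \eqref{eq:tilt} and the
Cauchy--Schwarz inequality,
\begin{equation}\label{eq:horizontal}
\int\vartheta|\sin\beta|\rho\le\frac{40W}\Lambda,\qquad
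\Big(\int\vartheta\rho\Big)^2\le\frac{80W}{\Lambda^2}.
\end{equation}

\emph{Step 4: the volume constraint.}
Let $\bar\ell(\tau)\in[L,2L]$ be the $dA$-average of $\ell$ over the slice at
height $\tau$, and put $\lambda=\bar\ell/\bar\ell(0)$. By
Proposition~\ref{prop:metric}(iii), $\lambda=1+O(1/m)$. The function
$\ell-\bar\ell$ has mean zero on each slice and is bounded by $L$. Integrating it
over the smaller of $E_\tau$ and its complement gives
\[
\Big|\frac1A\int_Sf\ell\,dA-\bar\ell\,(u-u_0)\Big|\le L\vartheta .
\]
Since $\int_Mf=0$, it follows from \eqref{eq:volume} that
\begin{equation}\label{eq:volume-defect}
\Big|\int(u-u_0)\lambda\rho\Big|\le\int\vartheta\rho+v,
\qquad v:=\frac{\sqrt m}A\int_{M\setminus U}|f| .
\end{equation}

For $m\ge3$ we have $|\sin\beta|\ge|t|$. By \eqref{eq:tail} and
\eqref{eq:calibration}, for every $\eps>0$,
\[
\int_{M\setminus U}|f|\le\eps\,e^{-cm}A
+\frac1\eps\int_{M\setminus U}|f|\,|\sin\beta|
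\le\eps\,e^{-cm}A+\frac{CAW}{\eps m}.
\]
Optimizing in $\eps$ gives $v^2\le Ce^{-cm}W$. By \eqref{eq:horizontal} and
\eqref{eq:volume-defect}, the left-hand side of \eqref{eq:H3} is at most
\[
\Big(\frac{40}\Lambda+\frac{240}{\Lambda^2}+Ce^{-cm}\Big)W .
\]
For large $m$, this is at most $\eps_0W$ by \eqref{eq:L}.

\emph{Step 5: conclusion.}
Lemma~\ref{lem:line} gives $W=0$, so $f=0$ almost everywhere in $U$. Then
\eqref{eq:calibration} shows that $f=0$ almost everywhere outside $U$. This
proves the claim. Thus $E_0$ and its complement are isoperimetric, and they are
the only isoperimetric regions of half volume.

In the solid case, $n=2m+2+k$ with $k\in\{0,1\}$ takes all large values. This
proves (a).

In the closed case, $M$ is diffeomorphic to $\mathbb S^n$, and $n=2m+1+k$ with
$k\in\{1,2\}$ takes all large values. The metric has positive sectional curvature
by Proposition~\ref{prop:metric}(i). By \eqref{eq:phi-0}, a neighborhood of
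$\{r=0\}$ in $M$ is diffeomorphic to the product of a ball in $\R^{2m+2}$ and
$\mathbb S^{k-1}$. Under this diffeomorphism, $\Sigma$ corresponds to the product
of the Simons cone and $\mathbb S^{k-1}$. So $\Sigma$ is singular at two points
if $k=1$ and along a circle if $k=2$. This proves (b).
\end{proof}

\end{document}
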